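# The monodromy conjecture for high-order poles on singular varieties, and dilations of residue forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a regular function and $\omega$ a holomorphic top-degree form on an $n$-dimensional complex variety with arbitrary singularities. We show that every pole of order at least $n-2$ of the naive motivic zeta function of $(f,\omega)$ is a root of a Bernstein–Sato polynomial attached to $(f,\omega)$. On surfaces and threefolds this covers all poles. For degenerations of Calabi–Yau $d$-folds, we show that poles of order at least $d-1$ give monodromy eigenvalues. The proof follows the strata of a resolution through a minimal model program, and turns antiderivatives of their residue forms into vector fields.

## 1. Introduction

A polynomial $f$ in $n$ variables has a motivic zeta function [DL], computed from a resolution, and a Bernstein–Sato polynomial $b_f$, whose roots exponentiate to monodromy eigenvalues.

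**Conjecture 1.1** (Igusa, Denef–Loeser). *Every pole of the motivic zeta function of $f$ is a root of $b_f$.*

The closest earlier results are these.

i) The conjecture holds for $n=2$ [Lo], for poles of order $n$ [NX], and for poles of order $n-1$ [Es].

ii) It holds for hyperplane arrangements [DY, Wu]. Divisors on the log canonical model always give roots [BSZ].

iii) Its direct transcriptions to singular ambient spaces, or to forms with zeros, fail already on surfaces [Ro, FV].

iv) The analogous question for degenerating Calabi–Yau varieties is studied in [HN], where it is answered for the largest pole.

We work on an arbitrary variety, with an arbitrary holomorphic form. To avoid the failures in (iii), we compute the Bernstein–Sato polynomial in the $\mathcal D$-module that is *extended by zero* across the singularities and the zeros of the form. If these lie in $\{f=0\}$, nothing needs to be extended.

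**Theorem 1.2.** *In this generality the conjecture holds for poles of order at least $n-2$. In particular, it holds for all poles in dimension at most three.*

We do not reach poles of order below $n-2$. Root multiplicities and equivariant zeta functions are not treated.

### 1.1. The idea of the proof

Suppose that $-q$ is not a root. A pole of order at least $n-2$ can only come from points, curves and surfaces cut out by divisors of ratio $q$. Each carries a residue form.

1. All these forms are exact. On a minimal model they are even exact relative to a part of the boundary. This follows from Artin's vanishing theorem.

2. Exactness excludes the points and forces the curves to be toric. On a surface, a Kodaira-type vanishing theorem turns exactness into a vector field that rescales the residue form. We call it a *dilation*.

3. The coefficient of order $n-2$ splits into one term for each surface. Dilations show that this term can be computed on the last model where the surface is present, and that it vanishes there.

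### 1.2. Sources of the ideas

Following strata through a minimal model program comes from [NX] and [Es]. That exactness of a residue form should cancel a pole goes back to [Lo] and [DJ], and is the principle of [Es] for curves. Logarithmic de Rham complexes and vanishing theorems are used to detect roots in [Wu] and [BSZ]. The invariant of Section 6, with its self-intersection terms, is modeled on those of Veys [Ve1, Ve2].

### 1.3. Precise form of the results

Let $X\subset\mathbb A^e$ be an irreducible affine variety of dimension $n\ge2$, and let $f\neq0$ be a regular function on it. Let $\omega\ne0$ be a rational $n$-form that is regular on a resolution of $X\setminus\{f=0\}$. Choose any regular function $g\ne0$ such that
$$U=X\setminus\{fg=0\}$$
is smooth and $\omega$ has no zeros on $U$.

By a *log resolution* we mean a projective morphism $\pi:Y\to X$ from a smooth variety, isomorphic over $U$, such that $D=Y\setminus U=\bigcup E_i$ is a simple normal crossing (snc) divisor. Put
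$$N_i=\operatorname{ord}_{E_i}f,\qquad \nu_i=1+\operatorname{ord}_{E_i}\omega .$$
Thus $\nu_i\ge1$ whenever $N_i=0$. With $E_I^\circ$ the open strata of $D$ and $\mathbb L=[\mathbb A^1]$, the naive motivic zeta function at $x\in f^{-1}(0)$ is
$$Z_x(T)=\sum_I[E_I^\circ\cap\pi^{-1}(x)]\prod_{i\in I}\frac{\mathbb L-1}{\mathbb L^{\nu_i}T^{-N_i}-1}.\tag{1}$$

As in [RV, Es], we adjoin rational powers of $\mathbb L$ to $K_0(\mathrm{Var}_{\mathbb C})\otimes\mathbb Q$ and invert all $\mathbb L^a-1$ with $a\ne0$. The *order of the pole $-q$* is the pole order of the Laurent series $Z_x(\mathbb L^qe^{-\tau})$ in $\tau$.

Let $\iota:U\to X\setminus\{f=0\}$ be the inclusion, and let $\mathcal D$ be the ring of differential operators on $\mathbb A^e$. The form $\omega f^s$ defines a canonical element $u$ of the right $\mathcal D[s]$-module $(\iota_!\omega_U)[s]f^s$; see Section 3. Let $b(s)$ be the monic polynomial of least degree with
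$$b(s)\,u\in uf\cdot\mathcal D[s].$$
For $X=\mathbb A^n$, $\omega=dx_1\wedge\dots\wedge dx_n$ and $g=1$, this is $b_f$.

**Main theorem.** *If $-q$ is a pole of $Z_x$ of order at least $n-2$, then $b(-q)=0$. The same holds for the Hodge and topological zeta functions.*

One may shrink $X$ around $x$, so the statement is local. By the Kashiwara–Malgrange theorem and duality, $e^{2\pi iq}$ is then a monodromy eigenvalue on the cohomology of $M_y\setminus\{g=0\}$, for the Milnor fiber $M_y$ of $f$ at some point $y$.

For the second result, let $Y$ be a smooth variety of dimension $d+1$, projective with connected fibers over a smooth affine curve. Let $f$ be a function on the curve with a single, simple zero. Assume that the reduced fiber $D$ over this zero is snc and that the other fibers $Y_t$ are smooth. Let $\omega$ be a nowhere vanishing top form on $Y\setminus D$. Define $Z(T)$ by (1), summing over all strata of $D$.

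**Theorem 1.3.** *If $-q$ is a pole of $Z(T)$ of order at least $d-1$, then $e^{2\pi iq}$ is an eigenvalue of monodromy on $H^d(Y_t,\mathbb C)$. This includes every multiple pole for Calabi–Yau threefolds.*

### 1.4. The structure of the paper

Section 2 fixes notation, and Section 3 proves the root criterion. Section 4 transfers it to the models of a minimal model program. Section 5 constructs dilations, and Section 6 studies the contribution of one surface. Section 7 proves both theorems.

## 2. Resolution strata and residues

Fix $q\in\mathbb Q$. The *defect* of $E_i$ is $\alpha_i=\nu_i-qN_i$. We call $E_i$ *positive*, *negative*, or a *$q$-component* when $\alpha_i$ is positive, negative, or zero. Every $q$-component has $N_i>0$.

A *$q$-stratum* is an irreducible component of an intersection of one or more $q$-components. According to dimension, we speak of $q$-points, $q$-curves and $q$-surfaces.

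On a $q$-stratum $W$, the iterated residue of $f^{-q}\omega$ is a top form $\omega_W$. It takes values in a rank one local system $\mathcal L$ with finite monodromy. It has order $\alpha_k-1$ along $W\cap E_k$ for $E_k\not\supset W$, and no other zeros or poles. We define the *defect* of any prime divisor over $W$ as one plus the order of $\omega_W$ along it.

Let $B=B_!\cup B_*$ be an snc divisor on a manifold or orbifold $W$, with its components divided into two groups. Extend $\mathcal L$ by derived direct image across $B_*$ and by zero across $B_!$. We write $H^\bullet(W\setminus B_*,B_!;\mathcal L)$ for the cohomology of this extension.

We use the following standard comparison ([EV]; see also [BSZ, §3]). The extension is quasi-isomorphic to the logarithmic de Rham complex of any lattice with residues $>0$ along $B_!$ and $\le0$ along $B_*$. In particular, $\omega_W$ has a class in this cohomology whenever all components of $B_!$ have positive defect.

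## 3. From residue classes to Bernstein–Sato roots

The sheaf $\mathcal V=\mathcal O_Y(-\sum\nu_iE_i)[s]f^s$ has a logarithmic connection with residues $\nu_i+sN_i$. The form $\omega f^s$ generates $\Omega^n_Y(\log D)\otimes\mathcal V$. For a logarithmic connection $\mathcal V'$, put
$$\mathcal C(\mathcal V')=R\Gamma\bigl(Y,\ \Omega_Y^\bullet(\log D)\otimes\mathcal V'\otimes\pi^*\mathcal D\bigr)[n].$$
This is the direct image to $\mathbb A^e$ of the $\mathcal D_Y$-module induced by $\mathcal V'$.

Along components with $N_i=0$, the residues of $\mathcal V$ are positive integers. Therefore
$$H^0\mathcal C(\mathcal V[1/f])=(\iota_!\omega_U)[s]f^s .$$
By definition, $u$ is the class of $\omega f^s\otimes1$. Any larger lattice with positive residues along those components gives the same module and the same element. Pulling back logarithmic forms thus shows that $u$ does not depend on $Y$. The polynomial $b$ exists because $\iota_!\omega_U$ is holonomic.

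Call a union $D_\infty$ of positive components *admissible* if $Y\setminus D_\infty$ has a proper morphism over $X$ to some $X\times\mathbb A^r$. The empty union is admissible.

**Proposition 3.1** (Root criterion). *Assume $b(-q)\ne0$. Let $D_\infty$ be admissible and let $W$ be a $q$-stratum. Put $B_!=W\cap D_\infty$, and let $B_*$ be the rest of the boundary of $W$. Then:*

*(a) the class of $\omega_W$ in $H^{\dim W}(W\setminus B_*,B_!;\mathcal L)$ is zero;*

*(b) the same holds on a general fiber of $W\to\pi(W)$, for $\omega_W$ divided by a local volume form of $\pi(W)$.*

*Proof.* Let $\mathcal V'\supset\mathcal V$ be obtained by allowing poles of large order along the positive components outside $D_\infty$. At $s=-q$, its residues are positive along $D_\infty$ and nonpositive elsewhere. Write $\mathcal C=\mathcal C(\mathcal V')$ and $\mathcal C_q=\mathcal C(\mathcal V'/(s+q))$.

*Step 1: $H^{-1}\mathcal C_q=0$.* The complex $\mathcal C_q$ is regular holonomic. Let $k:U\to X\times\mathbb A^r$ be the restriction of the given proper morphism, and let $p$ be the projection to $X$. By the comparison of Section 2 and properness, the de Rham complex of $\mathcal C_q$ is
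$$Rp_!\,Rk_*\mathcal L_U[n],$$
where $\mathcal L_U$ is the local system of $f^{-q}$.

The map $k$ is affine and quasi-finite, so $Rk_*\mathcal L_U[n]$ is perverse. The map $p$ is affine, so $Rp_!$ is left t-exact [BBD, §4.1]. Hence $\mathcal C_q$ has no cohomology in negative degrees. It follows that $s+q$ acts injectively on $H^0\mathcal C$.

*Step 2: the functional equation lifts to $H^0\mathcal C$.* Raise the allowed pole order by one along a component with $N_i>0$. The quotient complex is annihilated, up to an $\mathcal O$-linear homotopy, by the residue, which is a nonconstant linear polynomial in $s$. So $\mathcal C\to\mathcal C(\mathcal V'[1/f])$ becomes a quasi-isomorphism over $\mathbb C(s)$.

Write $b(s)u=ufP(s)$. The element
$$b(s)[\omega f^s]-[\omega f^{s+1}]P(s)\in H^0\mathcal C$$
maps to zero in $H^0\mathcal C(\mathcal V'[1/f])$, so it is $\mathbb C[s]$-torsion. By Step 1, it is killed by a polynomial that does not vanish at $-q$. Its image in $H^0\mathcal C_q$ is therefore zero.

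*Step 3: residue.* At $s=-q$ the connection has zero residue along the components containing $W$. The iterated Poincaré residue thus maps $\mathcal C_q$, $\mathcal D$-linearly, to the analogous complex $\mathcal C_W$ of $W$. It sends $\omega f^{-q}$ to $\omega_W$ and kills $\omega f^{1-q}$. As $b(-q)\neq0$, we obtain
$$[\omega_W\otimes1]=0\quad\text{in }H^0\mathcal C_W .$$

The map $\mathcal D\to\mathcal O$, $P\mapsto P(1)$, now gives (a). Over a general point of $\pi(W)$, the module $H^0\mathcal C_W$ is the direct image, under a closed embedding, of the Gauss–Manin bundle of the middle cohomology of the fibers. Our class is its section formed by the fiberwise classes. This gives (b). ∎

## 4. Strata along a minimal model program

### 4.1. Birational preliminaries

The principal divisor $\operatorname{div}(fg)$ has support $D$, so $(Y,D-\varepsilon\operatorname{div}(fg))$ is klt for small $\varepsilon>0$. By [BCHM] and the base point free theorem, there is a $(K_Y+D)$-minimal model program over $X$,
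$$Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_m,$$
with $K_{Y_m}+D_m$ semiample. The pairs $(Y_j,D_j)$ are $\mathbb Q$-factorial and dlt, and $U$ is untouched. Let $c_j$ be the extremal contraction of $Y_j$ that defines the next step. On $Y_j$ we have
$$K_{Y_j}+D_j\sim_{\mathbb Q}M_j:=\textstyle\sum\alpha_iE_i .$$

A $q$-stratum $W$ of $Y$ *lives on $Y_j$* if the first $j$ steps are isomorphisms at its generic point. Its transform $W_j$ is then a normal lc center, and adjunction gives a dlt pair $(W_j,\Theta)$ [Ko, §4.2]. The *boundary* $B=\lfloor\Theta\rfloor$ is the trace on $W_j$ of the other components of $D_j$. We have
$$\operatorname{div}\omega_W=M_j|_{W_j}-\Theta,\qquad K_{W_j}+\Theta\sim_{\mathbb Q}M_j|_{W_j}=\sum_{B'\subset B}\alpha(B')B' .\tag{2}$$
Zero-dimensional lc centers will be called *corners*. They are snc points of $(Y_j,D_j)$.

**Lemma 4.1.** *Every prime divisor of $W_j$ outside $B$ has coefficient $1-1/r$ in $\Theta$, for some integer $r\ge1$. If $r=1$, then $(Y_j,D_j)$ is snc at its generic point.*

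*Proof.* After cutting by general hyperplanes, we may assume that $W_j$ is a curve and the divisor is a point $p$. Take successive local index-one covers until the $n-1$ components through $p$ are Cartier. The resulting cover has some degree $r$, has one point over $p$, and is étale over the generic point of $W_j$.

Since $p$ is not an lc center, the preimage of $W_j$ is a minimal lc center near that point, hence a smooth curve. It is cut out by $n-1$ Cartier divisors in a Cohen–Macaulay variety, with generically reduced intersection. So the covering pair is snc. The cover of $W_j$ is totally ramified at $p$, and the Hurwitz formula gives the coefficient $1-1/r$. ∎

Consequently, if $\dim W\le2$, then $(W_j,\Theta)$ is a smooth orbifold with snc boundary $B$. On this orbifold, $\omega_W$ has no zeros or poles outside $B$. Cohomology of $W_j$ will be understood in the orbifold sense.

**Lemma 4.2.** *Let $W$ live on $Y_j$, and let $F$ be a positive-dimensional fiber of $c_j$ that meets $W_j$.*

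*(1) Among the lc centers meeting $F$ there is a smallest one. Each of them meets $F$ in a connected set.*

*(2) The fiber $F$ meets a component of $B$ with nonzero defect.*

*(3) If $W$ does not live on $Y_{j+1}$, then $\dim c_j(W_j)<\dim W$. If $W_j$ is a curve that is not contracted, then the step is an isomorphism near all its points other than corners.*

*Proof.* Part (1) is [Am, Theorems 4.4 and 6.6]. It applies because $-(K_{Y_j}+D_j)$ is $c_j$-ample.

The divisor $M_j$ is negative on the curves in $F$, so some $E_k$ with $\alpha_k\ne0$ meets $F$. The smallest center lies in $W_j\cap E_k$, which proves (2).

If $W_j$ lies in the exceptional locus, then (2) gives $c_j(W_j)=c_j(B)$. For a curve that is not contracted, $F\cap W_j$ is one point by (1), and this point is a corner by (2). ∎

### 4.2. Exactness on the models

We say that $\omega_W$ is *exact* on $W_j$ if its class in $H^{\dim W}(W_j\setminus B;\mathcal L)$ vanishes. We say that it is *relatively exact* if its class in $H^{\dim W}(W_j\setminus B_{\le0},B_{>0};\mathcal L)$ vanishes. The subscripts refer to defects.

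**Proposition 4.3.** *Assume $b(-q)\ne0$.*

*(1) There are no $q$-points. No $q$-curve or $q$-surface is generically finite over its image in $X$.*

*(2) If a $q$-surface $S$ lives on $Y_j$, then $\omega_S$ is exact on $S_j$.*

*(3) If a $q$-curve or $q$-surface lives on $Y_m$, then its residue form is relatively exact there. If the surface maps onto a curve in $X$, the same holds on the general fiber.*

*Proof.* Part (1) is Proposition 3.1(b) with $D_\infty=\varnothing$, since on a zero-dimensional fiber the class is a nonzero scalar.

For (2), take a log resolution $\mu:\tilde Y\to Y_j$ that is an isomorphism over the snc locus. By Lemma 4.1, the open stratum of $\tilde Y$ corresponding to $S$ is $S_j\setminus\operatorname{Supp}\Theta$ with finitely many points removed. The form is exact on it by Proposition 3.1(a).

Around the orbifold curves, $\mathcal L$ has nontrivial monodromy on the coarse space, so removing them does not change the cohomology. Removing points is injective on $H^2$. This proves (2).

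For (3), take $\mu:\tilde Y\to Y_m$ as above. Blow up further, over the intersections of positive with negative components, until the positive and negative parts of $\mu^*M_m$ are disjoint. Let $D_\infty$ be the support of the positive part. Its components are positive, because $(Y_m,D_m)$ is lc.

Choose rational functions $h_1,\dots,h_r$ generating $\mathcal O(kM_m)$ for some $k>0$. Then $(1:h_1:\dots:h_r)$ is a morphism on $\tilde Y$, and the preimage of $\mathbb A^r$ is $\tilde Y\setminus D_\infty$. So $D_\infty$ is admissible.

Proposition 3.1 now gives the assertion on general fibers. It also gives relative exactness on $W_m$ outside a finite set. For a curve, this set contains no corner. For a surface, it contains no corner where two positive boundary curves meet. At all points not of these two kinds, the extension of $\mathcal L$ has no local cohomology in degree $\dim W$, by the Künneth formula. Restriction to the complement of the finite set is therefore injective. ∎

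**In Sections 5 and 6 we assume the conclusions of Proposition 4.3.**

## 5. Exact residue forms

### 5.1. Curves

**Lemma 5.1.** *Let $C$ be a $q$-curve, and let $Y_j$ be the last model on which it lives. Then $C\simeq\mathbb P^1$, and $\Theta$ is supported on at most two points. If $j=m$, it consists of two corners. In a suitable coordinate,*
$$\omega_C=\mathrm{const}\cdot z^{\alpha}\,\frac{dz}z,\qquad\alpha\ne0 .$$

*Proof.* By Proposition 4.3(1), the curve is complete and its corners have nonzero defects. By (2), the degree of $K_C+\Theta$ is the sum of these defects.

If $j<m$, then $c_j$ contracts $C$, so this degree is negative. Hence there is a corner, the curve is rational, and $\deg\Theta<2$. By Lemma 4.1 there is room for only one more point in $\Theta$.

If $j=m$, the degree is nonnegative. Relative exactness provides an antiderivative of $\omega_C$. It is a nonzero section of an orbifold line bundle of degree $-\deg(K_C+\Theta)$, so the degree is zero. Without corners, $\omega_C$ would lift to an exact holomorphic form on a complete curve, which is impossible. So there are at least two corners, and they exhaust $\Theta$.

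The formula for $\omega_C$ follows from (2). ∎

The argument for $j=m$ also applies to the general fiber of a $q$-surface $S_m$ that maps onto a curve in $X$. That fiber is $\mathbb P^1$ with two corners of nonzero defect.

### 5.2. Dilations of surfaces

A *dilation* on an open part of a $q$-surface $(S_j,\Theta)$ is a vector field $\xi$ on the orbifold, tangent to $B$, with $L_\xi\omega_S=\omega_S$.

A dilation preserves $\Theta$ and every complete curve of negative self-intersection. It lifts to the minimal log resolution, and to the blow-up of any of its zeros.

**Lemma 5.2.** *Let $c:S'\to Z$ be a projective morphism from an open part of $S_j$ onto an affine variety. Suppose that $\omega_S$ is relatively exact on $S'$. Then $S'$ has a dilation in each of these cases:*

*(1) $-(K+\Theta)$ is $c$-ample;*

*(2) $Z$ is a point and $K+\Theta$ is nef and big;*

*(3) $K+\Theta\sim_{\mathbb Q}0$, and either $Z$ is a point and $S'$ has a corner, or $c$ is a $\mathbb P^1$-fibration whose general fiber has two corners.*

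*Proof.* Let $A$ be the orbifold canonical divisor plus $B$. It is the pullback of $K+\Theta$. The relative cohomology is computed by the complex
$$\mathcal O(-A)\xrightarrow{\ \nabla\ }\Omega^1(\log B)(-A)\xrightarrow{\ \nabla\ }\Omega^2(\log B)(-A)=\mathcal O\cdot\omega_S .\tag{3}$$
If $H^1(\mathcal O(-A))=0$, then relative exactness gives $\omega_S=\nabla\beta$ for a global form $\beta$. The vector field defined by $\iota_\xi\omega_S=\beta$ is a dilation.

In cases (1) and (2), this $H^1$ vanishes by the Kawamata–Viehweg theorem. In case (3), $\mathcal O(-A)$ is a direct summand of the structure sheaf of a cyclic étale cover of the orbifold. This cover is either ruled over an affine curve, or is a log Calabi–Yau surface with a corner, hence rational. Either way $H^1(\mathcal O)=0$. ∎

**Lemma 5.3.** *Suppose that a fiber of $c_j$ meets the $q$-surface $S_j$ in a curve $F$ having a component $\Gamma\not\subset B$. Then there is a dilation near $F$.*

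*Proof.* Suppose that two boundary curves $B_1\subset E_1$ and $B_2\subset E_2$ meet $F$. By Lemma 4.2(1), they cross at a corner $o\in F$, and no other boundary curve meets $F$.

No component $\Gamma'\not\subset B$ of $F$ passes through $o$. Otherwise, with $\theta$ its coefficient in $\Theta$, adjunction and $\Gamma'^2\le0$ would give
$$(K+\Theta)\cdot\Gamma'\ \ge\ \bigl(K+\Theta+(1-\theta)\Gamma'\bigr)\cdot\Gamma'\ \ge\ -2+(B_1+B_2)\cdot\Gamma'\ \ge\ 0 .$$
Since $F$ is connected, it contains a boundary curve, say $B_1$. As $E_2\cdot B_1>0$ and $c_j$ is extremal, $E_2$ is positive on every contracted curve. So $\Gamma$ meets $B_2$ away from $o$. Connectedness of $F\cap B_2$ gives $B_2\subset F$. Then $B_2^2=E_2\cdot B_2>0$, which is absurd.

Thus exactly one boundary curve meets $F$. It is negative, since $M_j\cdot\Gamma<0$. Near $F$, exactness and relative exactness therefore coincide. Apply Proposition 4.3(2) and Lemma 5.2(1). ∎

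### 5.3. The last model of a surface

**Proposition 5.4.** *Let $Y_l$ be the last model on which a $q$-surface $S$ lives. One of the following holds.*

*(A) The surface $S_l$ is complete, and $\mathbb G_m$ acts on $(S_l,\Theta)$, scaling $\omega_S$ with nonzero weight.*

*(B) After some blow-ups of corners, $S_l$ has a $\mathbb P^1$-fibration over $X$. The horizontal part of $\Theta$ is one or two sections, with nonzero defects. Every fiber that has a component outside the boundary has a dilation in its neighborhood.*

*Proof.* A dilation on a complete rational surface gives (A). Indeed, the linear algebraic group $\operatorname{Aut}^0(S_l,\Theta)$ then scales a power of $\omega_S$ by a nontrivial character.

*Case 1: $l<m$ and $c_l(S_l)$ is a curve.* The divisor $K+\Theta$ is negative on the general fiber. As in Lemma 5.1, this fiber has one corner, of negative defect, and at most one more point of $\Theta$. Lemma 5.3 gives (B).

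*Case 2: $l<m$ and $c_l(S_l)$ is a point.* Then $-(K+\Theta)$ is ample and $S_l$ is rational. If $B$ is irreducible, it is negative, and Lemma 5.2(1) gives (A).

Otherwise $B=B_1+B_2$ has a single corner $o$, by Lemma 4.2(1). Extremality of $c_l$ gives a rational function with divisor $a_1B_1-a_2B_2$, where $a_1,a_2>0$. Blow-ups of corners over $o$ make it a morphism, and we take the Stein factorization.

The fibers over $0$ and $\infty$ consist of boundary curves. On the other fibers $-(K+\Theta)$ is ample, and they meet only one boundary curve, a negative section. The complement of the boundary has not changed, so Lemma 5.2(1) applies near these fibers. This gives (B).

*Case 3: $l=m$ and $S_m$ maps onto a curve in $X$.* By the remark after Lemma 5.1, the general fiber has two corners. The semiample divisor $K+\Theta$ is then pulled back from the base. Lemma 5.2(3) gives (B).

In the remaining cases $l=m$, the surface $S_m$ is complete, and $K+\Theta$ is semiample of some Iitaka dimension $\kappa$.

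*Case 4: $\kappa=2$.* Lemma 5.2(2) gives a dilation. This is impossible, since a pair of log general type has finitely many automorphisms.

*Case 5: $\kappa=1$.* Let $c:S_m\to Z$ be the Iitaka fibration. By Lemma 5.1, it contracts all $q$-curves. So if the general fiber has a corner, it has two, with opposite nonzero defects, and Lemma 5.2(3) gives (B).

Suppose that the general fiber $F$ has no corner. We derive a contradiction. Kollár's vanishing and torsion-freeness theorems for klt pairs, together with relative duality, give $H^0(Z,R^1c_*\mathcal O(-A))=0$. So every class in $H^1(\mathcal O(-A))$ comes from $H^1(Z,c_*\mathcal O(-A))$.

Exactness in (3) therefore gives, for an affine cover $\{Z_a\}$ of $Z$, forms $\beta_a$ on $c^{-1}(Z_a)$ with
$$\nabla\beta_a=\omega_S,\qquad\beta_a-\beta_b=\nabla h_{ab},\qquad h_{ab}\in c_*\mathcal O(-A).$$
On the complete orbifold curve $F$, the bundle $\mathcal O(-A)$ is unitary flat, so $h_{ab}$ is flat along $F$. The corresponding dilations $\xi_a$ thus differ by vertical vector fields. They project to one global vector field $v$ on $Z$.

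We have $v\ne0$, because a vertical dilation would make the holomorphic form induced on $F$ exact. The flows of the $\xi_a$ trivialize the family of pairs wherever $v\neq0$. In the canonical bundle formula, the moduli part therefore has degree zero. The discriminant has coefficients at most $1$ and is supported on the zeros of $v$. So $K+\Theta$ is the pullback of a divisor of degree at most $0$. This contradicts $\kappa=1$.

*Case 6: $\kappa=0$.* If there is a corner, Lemma 5.2(3) gives (A). If $B=\varnothing$, then $\omega_S$ lifts to a nonzero holomorphic form on a projective orbifold and cannot be exact.

It remains to treat a nonempty $B$ without corners. It contains no $q$-curve, by Lemma 5.1. By (2), both $B_{>0}$ and $B_{<0}$ are nonempty. Run a $(K+\Theta-\varepsilon B_{>0})$-minimal model program on the surface. It is crepant for $K+\Theta$ and contracts no boundary curve, so the two parts stay disjoint.

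The program ends with a Mori fibration on which $B_{>0}$ is relatively ample. By (2), so is $B_{<0}$. As they are disjoint, the base is a curve and the general fiber has two corners. Lemma 5.2(3), applied to the induced fibration of $S_m$, gives (B). ∎

## 6. The contribution of a surface

### 6.1. An almost birational invariant

Fix $x\in f^{-1}(0)$ and a $q$-surface $S$. For $\alpha\ne0$ put
$$\varphi(\alpha)=\frac{\mathbb L-1}{\mathbb L^\alpha-1},\qquad \psi(\alpha)=-\varphi(\alpha)\varphi(-\alpha)=\mathbb L^\alpha\varphi(\alpha)^2 .$$
Then $\varphi(1)=1$, $\psi(\pm1)=\mathbb L$, and
$$\mathbb L-1+\varphi(\alpha)+\varphi(-\alpha)=0,\qquad(\mathbb L-1)\varphi(\alpha)+\varphi(\alpha)^2=\psi(\alpha).\tag{4}$$

A *smooth model* of $S$ is a smooth surface $S'$, birational to $S$ and projective over $X$, on which $\operatorname{div}\omega_S$ is snc.

On every smooth model, the curves $C$ of defect $0$ are disjoint projective lines, with residue $z^{\alpha_C}dz/z$ up to a constant, where $\alpha_C\neq0$. This holds on $S$ by Proposition 4.3(1) and Lemma 5.1, and it is preserved by blowing up and down. Define
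$$P(S')=\sum_{\Sigma}[\Sigma\cap\pi^{-1}(x)]\prod_{\Gamma\supset\Sigma}\varphi(\alpha(\Gamma))+\sum_{C}\psi(\alpha_C)\,C^2 .$$
Here $\Sigma$ runs over the open strata of $(S',\operatorname{div}\omega_S)$ that lie on no curve of defect $0$, and $\Gamma$ runs over the components of $\operatorname{div}\omega_S$. The last sum is over the curves of defect $0$ above $x$. Since $\varphi(1)=1$, further curves of defect $1$ may be added to the stratification.

A divisor $C$ over $S$ is *hyperbolic* if it has defect $0$ and $\alpha_C\ne\pm1$. Put $C^*=C\setminus\{0,\infty\}$.

Given a smooth model $S'$, blow up the center of $C$ repeatedly until $C$ appears. Let $\mathcal N_C(S')$ be its normal bundle at that moment, restricted to $C^*$. For two smooth models there is a natural rational isomorphism $\mathcal N_C(S')\dashrightarrow\mathcal N_C(S'')$. Let $d_C(S',S'')$ be the sum of its orders at the points of $C^*$.

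**Lemma 6.1.** *With the sum taken over hyperbolic divisors above $x$,*
$$P(S'')=P(S')+\sum_C\bigl(\psi(\alpha_C)-\mathbb L\bigr)\,d_C(S',S'').$$

*Proof.* By additivity, it suffices to treat the blow-up $S'\to S''$ of a point $p$ above $x$. Then $d_C=1$ if $C$ is a curve on $S''$ with $p\in C^*$, and $d_C=0$ otherwise.

Regard $p$ as a crossing of curves with defects $\alpha,\alpha'$, allowing the value $1$. The exceptional curve has defect $\alpha+\alpha'$.

- If $\alpha$, $\alpha'$ and $\alpha+\alpha'$ are nonzero, then $P$ is unchanged, by the identity $\varphi(\alpha+\alpha')\bigl(\mathbb L-1+\varphi(\alpha)+\varphi(\alpha')\bigr)=\varphi(\alpha)\varphi(\alpha')$.
- If $\alpha'=-\alpha\ne0$, the term $\varphi(\alpha)\varphi(-\alpha)$ is replaced by the equal term $\psi(\alpha)\cdot(-1)$.
- If $\alpha'=0$, so that $p$ lies on a curve $C$ of defect $0$, the new strata add $\psi(\alpha)$ by (4), while $C^2$ drops by one. So $P(S')-P(S'')=\psi(\alpha)-\psi(\alpha_C)$. This is zero unless $C$ is hyperbolic and $p\in C^*$, when it equals $\mathbb L-\psi(\alpha_C)$. ∎

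**Lemma 6.2.** *Let a smooth model $S'$ have a $\mathbb P^1$-fibration over $X$. Assume that the horizontal part of $\operatorname{div}\omega_S$ is one section or two disjoint sections, with nonzero defects. Assume also that, for each hyperbolic fiber component $C$, no other fiber component meets $C^*$. Then $P(S')=0$.*

*Proof.* A reducible fiber has a $(-1)$-curve that does not meet two of the sections. Indeed, a $(-1)$-curve of multiplicity one is never the only $(-1)$-curve in its fiber.

Contract such curves until all fibers are irreducible. By Lemma 6.1 and the last assumption, $P$ does not change. Now a fiber of defect $0$ contributes zero, since its self-intersection is zero. Every other fiber contributes a multiple of $\mathbb L-1+\varphi(\alpha)+\varphi(-\alpha)=0$. ∎

### 6.2. The invariant along the program

Let $\tilde S_j$ be the minimal log resolution of $(S_j,\Theta)$, for $0\le j\le l$. For a hyperbolic divisor $C$ that is a curve on $S$, let $j(C)$ be the index of the last model on which it lives. For other hyperbolic divisors, put $j(C)=0$.

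Let $j\ge j(C)$, and let $\tilde S_{j,C}$ be the surface obtained from $\tilde S_j$ by blowing up the center of $C$ until $C$ appears. We claim:

$(*)$ *On $\tilde S_{j,C}$, the set $C^*$ meets no other curve that is exceptional over $S_j$ or belongs to $\Theta$.*

If $C$ is a curve on $S_j$, this follows from Lemmas 5.1 and 4.1. Otherwise the center of $C$ lies on $B$, because divisors over other points have positive defect by (2). Over a point of $B$, the curves of the minimal log resolution and the branches of $\Theta$ form a chain. So $C$ either belongs to this chain or is created by blowing up a point of an snc divisor. In both cases it meets the other curves in at most two points, which must be $0$ and $\infty$.

We also use the following observation.

$(**)$ *On a smooth model containing $C$, a dilation defined near $C$ is tangent to no other curve through a point of $C^*$.*

Indeed, its restriction to $C$ would vanish at three points, hence identically. But it must rescale the residue along $C$.

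**Proposition 6.3.** *We have $d_C(\tilde S_j,\tilde S_{j+1})=0$ for $j(C)\le j<l$.*

*Proof.* Let $S_{j,C}$ be obtained from $\tilde S_{j,C}$ by contracting all exceptional curves over $S_j$ other than $C$. By $(*)$, this does not affect a neighborhood of $C^*$. We show that $S_{j,C}\dashrightarrow S_{j+1,C}$ is an isomorphism near each $p\in C^*$. By Zariski's main theorem, two possibilities must be excluded.

*A curve $\Gamma\ne C$ through $p$ is contracted.* Then $\Gamma$ lies in a fiber of $c_j$, and it is not in $\Theta$ by $(*)$. Lemma 5.3 gives a dilation near this fiber, and it preserves $\Gamma$.

Each successive center of $C$ lies on the transform of $\Gamma$ and on a curve of negative defect. Both curves are invariant, so the center is a zero of the dilation. The dilation therefore lifts to $\tilde S_{j,C}$, contradicting $(**)$.

*A curve $\Gamma'$ of $S_{j+1}$ has center $p$ on $S_{j,C}$.* By $(*)$, the crepant pullback of $\Theta$ near $p$ is a multiple of the smooth curve $C$, with coefficient at most $1$. So $\Gamma'$ has log discrepancy at least $1$ for $(S_j,\Theta)$. It has log discrepancy at most $1$ for $(S_{j+1},\Theta)$.

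On the other hand, on a common resolution, the pullback of $K_{Y_j}+D_j$ exceeds that of $K_{Y_{j+1}}+D_{j+1}$ by an effective divisor. Its support is the whole preimage of the exceptional locus of $c_j$ [KM, Lemmas 3.38 and 3.39]. Restricting to the transform of $S$, we see that the log discrepancy of $\Gamma'$ strictly increases. This is a contradiction. ∎

**Proposition 6.4.** *$P(\tilde S_l)=0$.*

*Proof.* In case (A) of Proposition 5.4, blow up fixed points of $\tilde S_l$ until the orbit closures form a fibration. Its source and sink are disjoint sections. Their defects are nonzero, because $\omega_S$ has nonzero weight. All other components of $\operatorname{div}\omega_S$ are vertical.

The group acts nontrivially on every hyperbolic curve $C$, so $C^*$ contains no fixed point. Hence these blow-ups preserve $P$, and Lemma 6.2 applies.

In case (B), blow up the required corners, and then the intersection points of the two sections. By $(*)$, no center lies on a set $C^*$, so $P$ is preserved. Property $(*)$ persists.

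Suppose that another fiber component meets $C^*$, for a hyperbolic fiber component $C$. By $(*)$, it is a curve of $S_l$ outside the boundary. So there is a dilation near this fiber. It lifts to our model and preserves both components, contradicting $(**)$. Lemma 6.2 applies again. ∎

## 7. High-order poles

*Proof of the Main theorem.* Assume $b(-q)\ne0$, and put $T=\mathbb L^qe^{-\tau}$. The factor of $E_i$ in (1) is
$$\frac{\mathbb L-1}{N_i\tau}+O(1)\quad\text{if }\alpha_i=0,\qquad\quad\varphi(\alpha_i)-\frac{\psi(\alpha_i)N_i}{\mathbb L-1}\,\tau+O(\tau^2)\quad\text{if }\alpha_i\ne0 .$$
For a $q$-stratum $W$, let $N_W$ be the product of the $N_i$ over the components containing it.

By Proposition 4.3(1), there are no $q$-points, and every $q$-curve $C$ meeting $\pi^{-1}(x)$ lies in it. Let $p$ run over the points where $C$ meets further components, with data $\alpha_p,N_p$.

By Lemma 5.1 and (4), we have $[C^\circ]+\sum_p\varphi(\alpha_p)=0$. So the terms of (1) lying on $C$ add up to
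$$-\frac{(\mathbb L-1)^{n-2}}{N_C\,\tau^{n-2}}\sum_p\psi(\alpha_p)N_p+O(\tau^{3-n}).\tag{5}$$
This excludes poles of order $n$ and $n-1$, and finishes the case $n=2$.

Let $n\ge3$. Let $E_1,\dots,E_{n-1}$ be the components containing $C$. Let $S^i\supset C$ be the $q$-surface cut out by all of them except $E_i$. From $\operatorname{div}(f)\cdot C=0$ we get
$$\sum_pN_p=-\sum_iN_i\,(C^2)_{S^i}.$$

Suppose that $C$ is hyperbolic. On $Y_{j(C)}$, the pair is snc along $C^*$, and no further component meets $C^*$. So the leading normal term of $f$ has no zeros or poles on $C^*$ there. On $Y$, it vanishes to order $N_p$ at $p$. Comparing normal bundles gives
$$\sum_{p\in C^*}N_p=\sum_iN_i\,d_C\bigl(S^i,\tilde S^i_{j(C)}\bigr).$$
By Proposition 6.3, we may replace $\tilde S^i_{j(C)}$ by the resolution $\tilde S^i_l$ of the last model of $S^i$.

Now $\psi(\alpha_p)$ equals $\psi(\alpha_C)$ at $0$ and $\infty$, and equals $\mathbb L$ elsewhere. Therefore
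$$-\sum_p\psi(\alpha_p)N_p=\sum_iN_i\Bigl(\psi(\alpha_C)(C^2)_{S^i}+\bigl(\psi(\alpha_C)-\mathbb L\bigr)\,d_C(S^i,\tilde S^i_l)\Bigr).$$
If $C$ is not hyperbolic, the same formula holds without the last term.

Since $N_i/N_C=1/N_{S^i}$, this distributes (5) among the surfaces containing $C$. Add the terms of (1) with exactly $n-2$ factors of defect zero. The coefficient of $\tau^{2-n}$ in $Z_x$ becomes
$$(\mathbb L-1)^{n-2}\sum_S\frac1{N_S}\Bigl(P(S)+\sum_{C\subset S}\bigl(\psi(\alpha_C)-\mathbb L\bigr)\,d_C(S,\tilde S_l)\Bigr).$$

Hyperbolic divisors that are not curves on $S$ have $d_C(S,\tilde S_l)=0$, by Proposition 6.3. So Lemma 6.1 identifies each bracket with $P(\tilde S_l)$, which vanishes by Proposition 6.4. The pole order is thus at most $n-3$.

The Hodge statement follows by specialization. For the topological zeta function, repeat the computation with Euler characteristics, $\mathbb L=1$, $\varphi(\alpha)=1/\alpha$ and $\psi(\alpha)=1/\alpha^2$. ∎

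*Proof of Theorem 1.3.* Put $n=d+1$ and $q_0=\min\nu_i/N_i$. The number $e^{2\pi iq_0}$ is a monodromy eigenvalue on $H^d$, by [HN, §3.3]. So let $q\ne q_0$, and suppose that $e^{2\pi iq}$ is not an eigenvalue.

On every snc model, the residue form of each $q$-stratum is then exact on the open stratum. Otherwise it would have a nonzero period on a compact cycle in a finite cover of that stratum. The tube construction of [Es, §3] is local near this cycle. It produces a monodromy eigencycle in $Y_t$, with eigenvalue $e^{2\pi iq}$, on which the closed form $\omega/df$ has a nonzero period.

Thus Proposition 4.3(1) and (2) hold, with $X$ replaced by the base curve.

The divisor $\sum(\nu_i-q_0N_i)E_i\sim_{\mathbb Q}K_Y+D$ is effective, vertical, and does not contain the whole fiber. By [Bi, Theorem 1.8], a $(K_Y+D)$-minimal model program with scaling over the curve terminates and contracts it. In particular, no $q$-stratum lives on the last model, so Proposition 4.3(3) is vacuous.

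Sections 5 and 6 and the computation above use only Lemmas 4.1 and 4.2 and the conclusions of Proposition 4.3. Hence the pole order at $-q$ is at most $n-3=d-2$, or zero if $d=1$. ∎

**Remark 7.1.** The argument stops at surfaces for the following reason. On a stratum of higher dimension, the complex (3) is longer. Exactness then gives a dilation only up to obstructions in the groups $H^{r-1}(\bigwedge^rT(-\log B))$ with $r\ge2$. On a log Fano threefold, Kodaira vanishing does not control the group with $r=2$.

## References

- [Am] F. Ambro, *Quasi-log varieties*, Proc. Steklov Inst. Math. 240 (2003).
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [Bi] C. Birkar, *Existence of log canonical flips and a special LMMP*, Publ. Math. IHÉS 115 (2012).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
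- [BSZ] N. Budur, Q. Shi, H. Zuo, *The monodromy conjecture for remarkable poles*, arXiv:2611.30999.
- [DY] D. Davis, R. Yang, *Multivariate V-filtrations and the Strong Monodromy Conjecture for hyperplane arrangements*, arXiv:2605.25314.
- [DJ] J. Denef, P. Jacobs, *On the vanishing of principal value integrals*, C. R. Acad. Sci. Paris 326 (1998).
- [DL] J. Denef, F. Loeser, *Motivic Igusa zeta functions*, J. Algebraic Geom. 7 (1998).
- [EV] H. Esnault, E. Viehweg, *Logarithmic de Rham complexes and vanishing theorems*, Invent. Math. 86 (1986).
- [Es] A. Esterov, *The monodromy conjecture for high-order poles, and norms of residue antiderivatives*, arXiv:2610.22111.
- [FV] L. Fonteyne, W. Veys, *On a generalized monodromy conjecture for curves using differential forms*, arXiv:2602.13109.
- [HN] L. H. Halle, J. Nicaise, *Motivic zeta functions of degenerating Calabi–Yau varieties*, Math. Ann. 370 (2018).
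- [Ko] J. Kollár, *Singularities of the minimal model program*, Cambridge, 2013.
- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge, 1998.
- [Lo] F. Loeser, *Fonctions d'Igusa p-adiques et polynômes de Bernstein*, Amer. J. Math. 110 (1988).
- [NX] J. Nicaise, C. Xu, *Poles of maximal order of motivic zeta functions*, Duke Math. J. 165 (2016).
- [Ro] B. Rodrigues, *On the monodromy conjecture for curves on normal surfaces*, Math. Proc. Cambridge Philos. Soc. 136 (2004).
- [RV] B. Rodrigues, W. Veys, *Poles of zeta functions on normal surfaces*, Proc. London Math. Soc. 87 (2003).
- [Ve1] W. Veys, *Stringy invariants of normal surfaces*, J. Algebraic Geom. 13 (2004).
- [Ve2] W. Veys, *Vanishing of principal value integrals on surfaces*, arXiv:math/0604221.
- [Wu] L. Wu, *The strong monodromy conjecture for hyperplane arrangements*, arXiv:2605.25335.
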